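\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{qn}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}

\newcommand{\Hyp}{\mathbb{H}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\til}{\widetilde}
\newcommand{\diam}{\operatorname{diam}}

\begin{document}

\title[Cannon-Thurston Maps without Model Manifolds]{Cannon-Thurston Maps for Surface Groups without Model Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of Mj's theorem that a surface Kleinian group without accidental parabolics has a Cannon-Thurston map. Punctures are allowed, and no model manifold is used. Local connectivity of connected limit sets of finitely generated Kleinian groups follows.
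\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The orbits of a Kleinian group $\Gamma$ in $\Hyp^3$ accumulate on a closed subset of the sphere at infinity $S^2$, called the limit set. For a quasi-Fuchsian surface group this set is a Jordan curve. For a degenerate surface group it is a continuum with no evident parametrization, and it may be the whole sphere.

\smallskip
\noindent{\bf Motivation and Statement of Results:}\\
The first question below is due to Cannon and Thurston \cite{CT}; see also Problem 14 of \cite{Th2}. For simply degenerate groups it is equivalent to the second.

\begin{qn}
Let $\Gamma$ be a surface Kleinian group without accidental parabolics. Does an equivariant map $\Hyp^2\to\Hyp^3$ have continuous boundary values?
\end{qn}

\begin{qn}
Must a connected limit set of a finitely generated Kleinian group be locally connected?
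\end{qn}

Mj \cite{Mj} answered both questions affirmatively. We give a new and much shorter proof of his theorem.

\smallskip
\noindent{\bf Theorems \ref{closed} and \ref{punctured}:} {\it
Let $S$ be a complete hyperbolic surface of finite area. Let $\rho:\pi_1(S)\to PSL_2(\mathbb{C})$ be a discrete faithful representation such that $\rho(g)$ is parabolic exactly when $g$ is. Put $N=\Hyp^3/\rho(\pi_1(S))$, and let $i:S\to N$ be a proper map that induces $\rho$ and sends cusps into cusps. Then the lift $\tilde i:\Hyp^2\to\Hyp^3$ has a continuous extension
$$\hat i:\Hyp^2\cup S^1\to\Hyp^3\cup S^2 .$$
The limit set equals $\hat i(S^1)$, and is therefore locally connected.}

\smallskip
Here {\it sending cusps into cusps} means that $\tilde i$ carries each horodisk based at a parabolic point into some horoball based at the corresponding point of $S^2$. As in \cite{Mj}, a theorem of Anderson and Maskit then settles the second question.

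\smallskip
\noindent{\bf Theorem \ref{lc}:} {\it If the limit set of a finitely generated Kleinian group is connected, it is locally connected.}

\smallskip
\noindent{\bf Relationship with the Ending Lamination Theorem:}\\
To our knowledge \cite{Mj} contains the only previous proof in this generality. It starts from the bi-Lipschitz model of Minsky \cite{Mi2} and Brock-Canary-Minsky \cite{BCM}, which is the main step in the Ending Lamination Theorem. It then builds a second model (split geometry), applies the Drilling Theorem, constructs quasiconvex ladders, and recovers hyperbolic geodesics from electric ones.

The present proof uses none of these, nor the hyperbolicity of the curve complex. Its inputs are standard results of Thurston, Bonahon, Canary and Tukia, all available by 1996. They are stated in Section \ref{classical}.

\smallskip
\noindent{\bf History:}\\
Before \cite{Mj}, Cannon-Thurston maps had been obtained in the following cases, among others:
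\begin{enumerate}
\item geometrically finite groups, by Floyd \cite{Fl} and Tukia \cite{Tu};
\item fibers of closed fibered 3-manifolds, by Cannon and Thurston \cite{CT};
\item closed surface groups of bounded geometry, by Minsky \cite{Mi1}, with generalizations by Mitra \cite{Mit} and Klarreich \cite{Kl};
\item punctured torus groups, by McMullen \cite{McM};
\item punctured surface groups of bounded geometry, by Bowditch \cite{Bow}.
\end{enumerate}
Mj later treated all finitely generated Kleinian groups \cite{Mj2}. We do not reprove that extension.

Several ideas below are borrowed. It was Mj who saw that the convex hulls of subsurface groups are the objects to control. Proposition \ref{hull} is a counterpart of his uniform graph quasiconvexity of split components, and like him we use the Covering Theorem and the area of the convex core boundary. We replace his use of drilling and of the model by a separation argument, related to Canary's disk-busting curves \cite{Ca1}.

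The count in Section \ref{curves} adapts the sweepout arguments that compare electric distance with distance in the curve complex. That comparison is due to Bowditch and Brock-Bromberg; see \cite{BB,BS,APT}, and also \cite{Br}. Finally, flow lines with well-behaved endpoints were used to prove continuous extension in \cite{CT}, and by Fenley \cite{Fe} and Frankel \cite{Fr} for quasigeodesic flows on closed manifolds. Our main observation is that chains of convex hulls can take the place of such a flow in every degenerate end.

\subsection{Broad Scheme of Proof}
In this sketch $S$ is closed. Sizes are measured in the Euclidean metric of the ball model.

\subsubsection{Walls:}
We construct a proper equivariant map $F:\Hyp^2\times\R\to\Hyp^3$ of odd degree whose {\it tracks} $t\mapsto F(p,t)$ converge at both ends, uniformly in $p$. Let $\lambda\subset\Hyp^2$ be a distant lift of a fixed closed geodesic. The {\it wall} $F(\lambda\times\R)$ is then small, because its middle part follows a distant axis and the rest consists of short tails of tracks. By a degree argument, the whole half-plane behind $\lambda$ has small image. This is the continuity we want.

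\subsubsection{Tracks:}
In a degenerate end we find simple closed geodesics $\alpha_k$ of bounded length, with $\alpha_k$ disjoint from $\alpha_{k+1}$ on $S$, that leave the end at a linear rate. We join successive pleated surfaces through them by straight-line homotopies. The $k$-th piece of any track lies in the convex hull of a subgroup carried by $S\setminus\alpha_k$. All these hulls are about as far from the origin as $\alpha_k$ is in the electric metric. Their Euclidean diameters are therefore summable in $k$, however long the pieces may be in the hyperbolic metric.

\subsubsection{Outline of the paper:}
Section \ref{classical} lists the results we quote. Section \ref{electric} defines a height function on $N$. Section \ref{curves} constructs the curves, Section \ref{hulls} locates the hulls, and Section \ref{tracks} constructs $F$. Section \ref{nopunct} gives the wall argument. Punctures are allowed throughout, but two steps need an extra argument in their presence, and these are given in Section \ref{punct}.

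\subsubsection{Notation:}
We write $\Gamma$ for $\pi_1(S)$, acting on $\Hyp^2$ and, through $\rho$, on $\Hyp^3$. A finite cover changes neither $\tilde i$ nor the limit set. So we assume that $S$ is orientable and contains two disjoint simple closed geodesics.

A {\it curve} is a simple closed geodesic $\alpha$ of $S$, or its homotopy class. Its geodesic representative in $N$ is $\alpha^*$. The curve graph, whose edges join disjoint curves, is connected. Bounds and $O(\cdot)$ may depend on $N$ and on any parameter named in the statement, but on nothing else.

\subsection{Euclidean Diameters}
We use the ball model of $\Hyp^3$ with center $o$. The letter $d$ denotes hyperbolic distance, and $\diam$ {\it always denotes Euclidean diameter}. A convex set $K$ at distance $s>0$ from $o$ lies in a half-space at distance $s$, which has diameter $2/\cosh s$. Hence
\begin{equation}\label{small}
\diam K\le 4e^{-d(o,K)}\qquad\text{for convex }K.
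\end{equation}
The $\Gamma$-translates of an axis, or of a horoball at a parabolic point, form a locally finite family. So their diameters tend to zero.

\section{Classical Results}\label{classical}

\subsection{Cusps and Ends}
Fix $\mu\in(0,1)$ below the Margulis constants in dimensions two and three. The thin part of a hyperbolic manifold $M$ consists of the points lying on an essential loop shorter than $\mu$. Its components are cusps and Margulis tubes. Let $M^0$ be the complement of the cusps.

The {\it depth} of a point of $N$, or of any lift of it, is its distance from $N^0$. A loop in $N$ representing a curve cannot lie in a cusp, so the depth of its points is at most its length. A map $f:S\to N$ inducing $\rho$ is {\it cusp-preserving} if the depth of $f(p)$ tends to infinity as $p$ approaches the punctures.

\begin{theorem}[Thurston \cite{Th1}, Bonahon \cite{Bon}]\label{tame}
There is an identification $N=S\times\R$, with $N^0=S^0\times\R$, for which the inclusion $f_0$ of $S\times\{0\}$ is cusp-preserving. The positive end of $N^0$ is of one of the following two kinds, and likewise the negative end.
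\begin{enumerate}
\item {\rm Geometrically finite.} The complement of the open $1$-neighborhood of the convex core has a component $E$ such that $E\cap N^0$ agrees with $S^0\times[0,\infty)$ outside a compact set. Moreover $\partial E$ is the image of a cusp-preserving embedding of $S$.
\item {\rm Degenerate.} There are curves $\beta_n$ and points of $\beta_n^*\cap N^0$ that exit the end.
\end{enumerate}
\end{theorem}

We place $o$ over a point of $S^0\times\{0\}$. The {\it straight-line homotopy} between two maps $f,f'$ inducing $\rho$ joins the points $\tilde f(p)$ and $\tilde f'(p)$ by a geodesic segment, where $\tilde f,\tilde f'$ are the equivariant lifts.

\begin{lemma}\label{cross}
The straight-line homotopy between two cusp-preserving maps is proper, and the preimage of $N^0$ under it is compact. The image of a cusp-preserving map meets every proper path in $N^0$ that joins the two ends.
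\end{lemma}

\begin{proof}
Both lifts carry a small horodisk at a parabolic point deep into the horoball with the same stabilizer. Horoballs are convex, so depth tends to infinity at the punctures uniformly during the homotopy. This gives the first assertion. It follows that every cusp-preserving map has the same mod $2$ intersection number with the path as $f_0$ has, namely $1$.
\end{proof}

\subsection{Lipschitz Surfaces}

\begin{lemma}\label{bers}
There is $L\ge1$ with the following property. Let $X$ be a complete connected orientable hyperbolic surface of area at most $4\pi|\chi(S)|$, other than a thrice-punctured sphere. Then each point of $X^0$ lies on a simple, essential, non-peripheral loop shorter than $L$.
\end{lemma}

\begin{proof}
By Bers' theorem, $X$ has a pants decomposition of bounded length (see \cite{Bu}). Each point of $X^0$ is within bounded distance of the standard collar of a pants curve, hence of a simple loop of bounded length parallel to that curve. Push this loop to the point along a shortest arc.
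\end{proof}

A {\it Lipschitz surface} $(X,f)$ is a complete finite-area hyperbolic metric $X$ on $S$ together with a $1$-Lipschitz map $f:X\to N$ inducing $\rho$. Such a map does not lengthen peripheral loops. So it is cusp-preserving, and $f^{-1}(N^0)\subset X^0$.

\begin{theorem}[Canary {\cite[Section 5]{Ca2}}]\label{sweep}
For any curves $\beta,\beta'$ there is a continuous family of Lipschitz surfaces $(X_t,\phi_t)$, $0\le t\le1$, with $\beta^*\subset\phi_0(X_0)$ and $\beta'^*\subset\phi_1(X_1)$.
\end{theorem}

Canary's surfaces have cone points. The version above is obtained by uniformizing them, as in \cite[Section 4]{Br}. It is stated in this form, with punctures allowed, in \cite[Section 2]{APT}.

\subsection{Regions and Hulls}

\begin{defn}
Let $\alpha$ be a curve. An {\bf $\alpha$-region} is the closure $Y$ of a component of the complement in $\Hyp^2$ of the lifts of $\alpha$. Let $G\subset\Gamma$ be its stabilizer and $\Lambda\subset S^2$ the limit set of $G$. The {\bf hull} $K(Y)\subset\Hyp^3$ is the convex hull of $\Lambda$.
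\end{defn}

The limit set of $G$ in $S^1$ is a Cantor set. Its gaps are cut off by the lifts of $\alpha$ that bound $Y$.

\begin{lemma}\label{pleated}
Let $\alpha,\alpha'$ be disjoint or equal curves. There is a Lipschitz surface $(X,f)$ with $f(\alpha)=\alpha^*$ and $f(\alpha')=\alpha'^*$, such that $\tilde f(Y)\subset K(Y)$ for every $\alpha$-region and every $\alpha'$-region $Y$.
\end{lemma}

\begin{proof}
Extend $\alpha\cup\alpha'$ to a maximal lamination by finitely many leaves whose ends spiral to $\alpha\cup\alpha'$ or run out the cusps. Take the pleated surface realizing it \cite{Th1,CEG}, parametrized so that $\alpha$ and $\alpha'$ remain geodesic. The vertices of an ideal triangle in $Y$ are fixed points of elements of $G$. The triangle is mapped to the ideal triangle spanned by the corresponding fixed points in $S^2$, which lies in $K(Y)$. These triangles are dense in $Y$.
\end{proof}

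Write $K=K(Y)$. In the Klein model $K\cup\Lambda$ is a compact convex set, so $\partial K\cup\Lambda$ is a 2-sphere. When $K$ lies in a plane we follow the usual convention that this sphere is the double of the disk $K\cup\Lambda$.

\begin{theorem}\label{gf}
For every region $Y$ the following hold.
\begin{enumerate}
\item {\rm (Covering Theorem \cite{Th1,Ca2}.)} The group $G$, being finitely generated and of infinite index in $\Gamma$, is geometrically finite. That is, $K/G$ is compact outside the cusps of $\Hyp^3/G$.
\item {\rm (Tukia \cite{Tu}.)} The actions of $G$ on $\Hyp^2$ and $\Hyp^3$, being geometrically finite with the same parabolics, have equivariantly homeomorphic limit sets.
\item {\rm (Thurston \cite{Th1}; see \cite{EM}.)} In its path metric, $\Sigma=\partial K/G$ is a complete hyperbolic surface of finite area, with $\chi(\Sigma)=2\chi(Y/G)$. Its peripheral loops represent parabolic elements of $G$.
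\end{enumerate}
\end{theorem}

By (1), the image of $K$ in $N$ meets $N^0$ in a compact set. By (2), $\Lambda$ is a Cantor set, which cannot separate a sphere, so $\Sigma$ is connected. By (3), Lemma \ref{bers} applies to $\Sigma$, and the natural $1$-Lipschitz map $\Sigma\to N$ takes $\Sigma\setminus\Sigma^0$ into $N\setminus N^0$.

\section{Electric Geometry}\label{electric}

A {\it deep tube} is the set of points of a Margulis tube of $N$ at distance at least $L$ from its complement, provided this set is nonempty. Deep tubes are compact, connected and pairwise at least $2L$ apart.

\begin{lemma}\label{inj}
For each $R$ there is $\epsilon(R)\in(0,\mu)$ such that a point of depth at most $R$ lying on an essential loop shorter than $\epsilon(R)$ belongs to a deep tube.
\end{lemma}

\begin{proof}
A point $x$ of depth at most $R$ outside the deep tubes is within $L+R$ of a point $y$ outside the thin part. Choose lifts $\tilde x,\tilde y$ that are as close. If $g\ne1$ moves $\tilde x$ by less than $\epsilon$, then the points $g^n\tilde y$ with $0\le n\le1/\epsilon$ are $\mu$-separated and lie within $L+R+1$ of $\tilde x$. Comparing volumes bounds $\epsilon$ from below.
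\end{proof}

\begin{defn}
The {\bf electric length} of a path in $N^0$ is the length of its part outside the deep tubes. The {\bf height} $h(x)$ of $x\in N^0$ is its electric distance from $S^0\times\{0\}$, taken with a minus sign on $S^0\times(-\infty,0]$. We extend $h$ to $N$ by composing with the nearest point retraction $\nu:N\to N^0$, and we also write $h$ for its lift to $\Hyp^3$. For a curve $\alpha$, put $h(\alpha)=\max_{\alpha^*}h$.
\end{defn}

The function $h$ is constant on each deep tube. Along a path of length $s$ and depth at most $R$ it changes by at most $e^Rs$.

\begin{lemma}\label{line}
The restriction of $h$ to $N^0$ is proper. There is a proper path $r$ in $N^0$, from the negative end to the positive end, along which $h$ is nondecreasing. For $R\ge1$, the part of $r$ where $|h|\le R$ is covered by $O(R)$ deep tubes and $O(R)$ unit balls centered in $N^0$ outside the deep tubes.
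\end{lemma}

\begin{proof}
A path of electric length at most $L$ meets at most one deep tube, and a compact set meets finitely many. So the electric $L/2$-neighborhood of a compact set is relatively compact. By induction $h$ is proper on $N^0$, and collapsing each deep tube to a point gives a proper length space.

In that space take a limit of shortest paths from $S^0\times\{0\}$ to points exiting the positive end. This is a ray on which $h$ equals arclength. Inserting an arc in each deep tube that it visits gives a ray in $N^0$. Do the same at the negative end, and join the two rays inside the connected set $N^0\cap h^{-1}(0)$. Each ray visits a deep tube at most once and travels at least $2L$ between visits, which gives the last assertion.
\end{proof}

\begin{lemma}\label{loop}
If $x\in N$ lies on a loop of length at most $R$ representing a curve $\alpha$, then $|h(x)-h(\alpha)|$ is bounded in terms of $R$.
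\end{lemma}

\begin{proof}
Let $g$ be the element given by the loop and a lift $\tilde x$. The displacement $\delta$ of $g$ at distance $s$ from its axis satisfies
$$\sinh^2(\delta/2)=a\cosh^2s+b\sinh^2s$$
for some $a,b\ge0$. Move from $\tilde x$ straight towards the axis. Then $\delta$ decreases, so the depth stays at most $R$. After distance $u$, the quantity $\sinh(\delta/2)$ has been divided by at least $\cosh u$. So after a bounded distance either we have reached the axis, or $\delta<\epsilon(R)$ and the rest of the path projects into one deep tube. Thus $h(x)$ is boundedly close to the height of a point of $\alpha^*$. Finally, $\alpha^*$ has length and depth at most $R$.
\end{proof}

The next lemma is a form of the Bounded Diameter Lemma of Thurston and Bonahon that allows compressible surfaces.

\begin{lemma}\label{bdl}
Let $X$ be as in Lemma \ref{bers}, and let $f:X\to N$ be any $1$-Lipschitz map such that $f(X^0)$ has depth at most $R$. Let $Z$ be the set of points of $X^0$ lying on a simple essential loop, shorter than $\mu$, whose image is null-homotopic. Then the Lebesgue measure of $h(f(X^0\setminus Z))$ is bounded in terms of $R$.
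\end{lemma}

\begin{proof}
Put $\epsilon=\epsilon(R)$ and let $x\in X^0\setminus Z$. A shortest essential loop at $x$ is simple. If it is shorter than $\epsilon$, then $f(x)$ lies in a deep tube. Such points contribute only countably many heights. By the area bound, the remaining points are covered by boundedly many $\epsilon$-balls centered at such remaining points. On each of these balls $h\circ f$ varies by a bounded amount.
\end{proof}

\begin{cor}\label{level}
For a Lipschitz surface $(X,f)$, the set $h(f(X^0))$ is an interval of bounded length. If a curve $\alpha$ has length at most $R$ on $X$, the distance from $h(\alpha)$ to this interval is bounded in terms of $R$.
\end{cor}

\begin{proof}
By Lemma \ref{bers}, $f(X^0)$ has depth at most $L$. Since $Z$ is empty and $X^0$ is connected, Lemma \ref{bdl} gives the first assertion. For the second, apply Lemma \ref{loop} at the image of a point where the $X$-geodesic representing $\alpha$ meets $X^0$.
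\end{proof}

\section{Curves Exiting a Degenerate End}\label{curves}

\begin{prop}\label{sequence}
Suppose the positive end is degenerate. There are a constant $L_1$ and curves $\alpha_0,\alpha_1,\dots$ such that
\begin{enumerate}
\item $\alpha_k$ and $\alpha_{k+1}$ are disjoint;
\item each $\alpha_k^*$ has length at most $L_1$;
\item for $R\ge1$, only $O(R)$ indices $k$ satisfy $h(\alpha_k)\le R$.
\end{enumerate}
\end{prop}

\begin{proof}
Call a curve {\it short} on $X$ if its length there is less than $L$. Let $\GG$ be the graph whose vertices are the curves short on some Lipschitz surface, two being adjacent if they are short on the same one. By Corollary \ref{level}, heights of adjacent vertices differ by at most some $D>0$. The geodesics in $N$ of vertices with bounded $|h|$ have bounded length and meet a fixed compact set, so there are finitely many such vertices. In particular $\GG$ is locally finite.

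\smallskip
\noindent{\bf Step 1: A geodesic ray in $\GG$.}
Let $\beta_n$ be as in Theorem \ref{tame}, and apply Theorem \ref{sweep} to $\beta_1$ and $\beta_n$. Every $X_t$ has a short curve, and being short is an open condition in $t$. So all the curves short on members of this family lie in one component of $\GG$. By Corollary \ref{level}, those short on $X_0$ belong to a finite set independent of $n$, and the heights of those short on $X_1$ tend to $+\infty$ with $n$. Hence some vertex $a_0$ is connected to vertices of arbitrarily large height.

The vertices of its component with $|h|\le D$ lie within some distance $j_0$ of $a_0$. So on a geodesic from $a_0$ to a vertex of positive height, all vertices after the $j_0$-th have positive height. By local finiteness these geodesics subconverge to a geodesic ray $a_0,a_1,\dots$ with $h(a_j)>0$ for $j>j_0$.

\smallskip
\noindent{\bf Step 2: Counting.}
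For each $j$ choose a Lipschitz surface $(X_j,\psi_j)$ on which $a_j$ and $a_{j+1}$ are short. If some curve is short on both $X_j$ and $X_{j'}$, with $j<j'$, then $a_j$ and $a_{j'+1}$ are at most $2$ apart in $\GG$, and so $j'=j+1$. Thus {\it each curve is short on at most two of the $X_j$}.

By Lemma \ref{cross}, $\psi_j(X_j^0)$ meets $r$ at some point $y_j$. By Corollary \ref{level}, $|h(y_j)-h(a_j)|$ is bounded. By Lemma \ref{bers}, some curve short on $X_j$ is represented in $N$ by a loop through $y_j$ shorter than $L$.

Now use the cover of $r$ in Lemma \ref{line}. A loop shorter than $L$ that meets a deep tube stays in the surrounding Margulis tube, so the only curve it can represent is the core. A loop shorter than $L$ that meets one of the unit balls is homotopic to a loop shorter than $L+2$ at its center. By Lemma \ref{inj} and comparison of volumes, such loops fall into boundedly many homotopy classes. Hence only $O(R)$ indices $j$ have $|h(a_j)|\le R$. By Step 1, only $O(R)$ have $h(a_j)\le R$.

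\smallskip
\noindent{\bf Step 3: Making successive curves disjoint.}
We claim that $a_j$ and $a_{j+1}$ are joined in the curve graph by a path of boundedly many curves, each of bounded length on $X_j$. Suppose they intersect, and realize them as $X_j$-geodesics. If they do not fill, a boundary component of a regular neighborhood of their union provides a curve disjoint from both, of length at most $4L$.

If they fill, their intersection number is bounded by the Collar Lemma. So the pair has one of finitely many topological types. For each type choose a path in the curve graph, and represent its vertices by closed edge paths in the graph $a_j\cup a_{j+1}$. On $X_j$ each edge is shorter than $L$, and the claim follows.

Concatenating these paths gives a sequence $\alpha_k$ satisfying (1) and (2). By Corollary \ref{level}, the curves of the $j$-th path have heights boundedly close to $h(a_j)$. So (3) follows from Step 2.
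\end{proof}

\section{Heights of Hulls}\label{hulls}

In this section $\alpha$ is a curve such that $\alpha^*$ has length at most $L_1$, and $Y$ is an $\alpha$-region. The symbols $G,\Lambda,K,\Sigma$ are as in Theorem \ref{gf}. Bounds may depend on $L_1$, but not on $\alpha$ or $Y$.

\begin{prop}\label{hull}
There is a constant $D_1$ such that, if $h(\alpha)>D_1$, every point of $K$ lying over $N^0$ has height at least $h(\alpha)-D_1$.
\end{prop}

We first control the boundary surface $\Sigma$. It is compressible, but the next lemma shows that its short compressions occur only near $\alpha^*$.

\begin{lemma}\label{bust}
Let $c$ be a simple, essential, non-peripheral loop in $\Sigma$, and let $\tilde c$ be a component of its preimage in $\partial K$. If an open ball or open horoball $Q$ contains $\tilde c$, then $Q$ meets a lift of $\alpha^*$.
\end{lemma}

\begin{proof}
Let $Q^+$ be $Q$, together with its base point if it is a horoball. This set is convex in the Klein model. Since $\tilde c$ is a circle or a properly embedded line, its closure $\hat c$ is a Jordan curve in the sphere $\partial K\cup\Lambda$. It lies in $Q^+$ and contains at most one point of $\Lambda$.

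We claim that both complementary disks of $\hat c$ meet $\Lambda$. Suppose one of them, $\Delta$, lies in $\partial K$. Let $\til\Sigma'\subset\Delta$ be the component of the preimage of $\Sigma\setminus c$ adjacent to $\tilde c$ on that side. It covers a component $\Sigma'$ of $\Sigma\setminus c$, whose fundamental group is non-abelian and injects into $\pi_1(\Sigma)$. Loops in $\til\Sigma'$ contract in $\Delta$, so $\til\Sigma'$ is the universal cover of $\Sigma'$. Its stabilizer in $G$ is therefore non-abelian, and has an infinite limit set contained in $\Delta\cup\hat c$. This contradiction proves the claim.

The two disks thus partition $\Lambda\setminus\hat c$ into two nonempty relatively closed sets. Transfer this partition to $S^1$ by Theorem \ref{gf}(2). Choose an arc of $S^1$ joining the two sets and avoiding the omitted point, if there is one. By compactness the arc contains a gap of the Cantor set with one endpoint in each set. This gap is cut off by a lift of $\alpha$. The corresponding lift $\sigma\subset K$ of $\alpha^*$ has its endpoints on opposite sides of $\hat c$.

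Suppose $\sigma$ misses $Q$. Then its closure $\bar\sigma$ misses $Q^+$. In the Klein model, project $\bar\sigma$ radially onto $\partial K\cup\Lambda$ from a point of $Q$ interior to $K$. (If $K$ is planar, simply take the copy of $\bar\sigma$ in one sheet of the double.) The new path has the same endpoints, and it misses $Q^+$ because $Q^+$ is convex. So it joins the two sides of $\hat c$ without meeting $\hat c$, which is impossible.
\end{proof}

\begin{lemma}\label{boundary}
Let $f:\Sigma\to N$ be the natural map. Then $I=h(f(\Sigma^0))$ is an interval of bounded length.
\end{lemma}

\begin{proof}
Suppose a point of $f(\Sigma^0)$ had depth greater than $L+L_1$. The loop given by Lemma \ref{bers} would then lift into an open horoball all of whose points have depth greater than $L_1$. No lift of $\alpha^*$ meets such a horoball, contrary to Lemma \ref{bust}. So Lemma \ref{bdl} applies, and $h(f(\Sigma^0\setminus Z))$ has bounded measure.

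Let $x\in Z$. The loop at $x$ in the definition of $Z$ is non-peripheral, since $x\in\Sigma^0$. It lifts to a closed loop inside the $\mu$-ball about a lift of $x$. By Lemma \ref{bust}, $f(x)$ is within $\mu$ of $\alpha^*$. Hence $h(f(Z))$ also has bounded measure. As $\Sigma^0$ is connected, the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{hull}]
Consider a proper ray in $N^0$ starting in the image of $K$, and lift it starting in $K$. The image of $K$ meets $N^0$ in a compact set, so the lift must meet $\partial K$. Therefore {\it every such ray contains a point whose height lies in $I$}. We apply this to an ascending ray and to a descending one.

Take a Lipschitz surface $(X,\phi)$ whose image contains $\alpha^*$ (Lemma \ref{pleated}). By Lemma \ref{cross}, the path-connected set $\nu(\phi(X^0))$ joins a point of $\alpha^*\cap N^0$ to $r$. Follow a path in this set and then follow $r$ upwards. By Corollary \ref{level} and Lemma \ref{loop}, the height along this ray is at least $h(\alpha)-O(1)$. Hence $\max I\ge h(\alpha)-O(1)$.

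Now let $x\in N^0$ be in the image of $K$. Follow an almost shortest electric path from $x$ to $S^0\times\{0\}$, and then go out the negative end within $S^0\times(-\infty,0]$. The height along this ray is at most $\max\{h(x),0\}+1$. Hence $\min I\le\max\{h(x),0\}+1$.

By Lemma \ref{boundary}, $\max\{h(x),0\}\ge h(\alpha)-D_1$ for a suitable constant $D_1$.
\end{proof}

\section{Constructing the Tracks}\label{tracks}

All degrees are taken mod $2$. Recall that a proper map $F$ from a 3-manifold $M$ to a 3-manifold without boundary has a degree at each point $y\notin F(\partial M)$. This degree is locally constant in $y$, vanishes off the image, and depends only on the restriction of $F$ to a neighborhood of $F^{-1}(y)$.

\begin{prop}\label{F}
There is a proper equivariant map $F:\Hyp^2\times\R\to\Hyp^3$ of degree one such that, as $T\to\infty$,
\begin{equation}\label{tails}
\sup_{p\in\Hyp^2}\diam F(\{p\}\times[T,\infty))\to0,\qquad
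\sup_{p\in\Hyp^2}\diam F(\{p\}\times(-\infty,-T])\to0 .
\end{equation}
\end{prop}

We describe $F$ on $\Hyp^2\times[0,\infty)$. The other half is symmetric. On $\Hyp^2\times[0,1]$ it is the straight-line homotopy from $\tilde f_0$ to the lift of a cusp-preserving map $f_1$ chosen below.

\subsection{Geometrically Finite Ends}
Let $f_1$ parametrize $\partial E$, as in Theorem \ref{tame}(1). Let $F(p,1+t)$, for $t\ge0$, be the unit speed geodesic ray from $\tilde f_1(p)$ heading directly away from the convex hull of the limit set of $\Gamma$. These rays project into $E$. Their tails beyond time $T$ are at distance at least $T-O(1)$ from $o$. So \eqref{tails} follows from \eqref{small}.

\subsection{Degenerate Ends}
Take the curves $\alpha_k$ of Proposition \ref{sequence} and put $m_k=h(\alpha_k)-D_1$. After discarding an initial segment of the sequence, $m_k\ge1$ for all $k$. By Proposition \ref{sequence}(3),
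\begin{equation}\label{sum}
\sum_k m_k^{-s}<\infty\qquad\text{for every }s>1 .
\end{equation}
For $k\ge1$ let $f_k$ be the map given by Lemma \ref{pleated} for $\alpha_{k-1}$ and $\alpha_k$. On $\Hyp^2\times[k,k+1]$ let $F$ be the straight-line homotopy from $\tilde f_k$ to $\tilde f_{k+1}$.

For $p\in\Hyp^2$ let $K_k(p)$ be the hull of an $\alpha_k$-region containing $p$. It contains both $\tilde f_k(p)$ and $\tilde f_{k+1}(p)$. So successive hulls $K_k(p)$ intersect, and by convexity
$$F(\{p\}\times[k,k+1])\subset K_k(p)\qquad(k\ge1).$$
By Proposition \ref{hull},
\begin{equation}\label{high}
h\ge m_k\quad\text{at all points of $K_k(p)$ lying over $N^0$.}
\end{equation}
The next lemma therefore gives \eqref{tails}.

\begin{lemma}\label{chain}
As $n\to\infty$, we have $d(o,K_n(p))\to\infty$ and $\diam\bigcup_{k\ge n}K_k(p)\to0$, both uniformly in $p$.
\end{lemma}

\begin{proof}[Proof when $S$ is closed]
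Here $N^0=N$, the function $h$ is $1$-Lipschitz, and $h(o)=0$. So $d(o,K_k(p))\ge m_k$. By \eqref{small} the union has diameter at most $4\sum_{k\ge n}e^{-m_k}$, which tends to zero by \eqref{sum}.
\end{proof}

The punctured case is proved in Section \ref{horo}.

\subsection{Properness and Degree}

\begin{proof}[End of the proof of Proposition \ref{F}]
Let $\bar F:S\times\R\to N$ be the quotient map. It is proper on each $S\times[-T,T]$, by Lemma \ref{cross} and the construction. For both kinds of end, $d(o,F(p,t))\to\infty$ as $|t|\to\infty$, uniformly in $p$. Hence $\bar F$ is proper. It induces an isomorphism of fundamental groups, so $F$ is proper as well and has the same degree.

The restriction of $\bar F$ to $S\times[0,\infty)$ maps the boundary homeomorphically onto $S\times\{0\}$. So its degrees over the two sides of $S\times\{0\}$ differ by one. Heights are bounded below on the part of its image in $N^0$, by Lemma \ref{cross} together with \eqref{high} or Theorem \ref{tame}(1). Its degree is therefore zero over the lower side and one over the upper side. Symmetrically, the restriction to $S\times(-\infty,0]$ has degree zero over the upper side. The total degree is one.
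\end{proof}

\section{Cannon-Thurston Maps for Closed Surfaces}\label{nopunct}

Fix a finite union $\gamma$ of closed geodesics that cuts $S$ into disks and once-punctured disks. Call their lifts to $\Hyp^2$ {\it lines}, and call the closures of the complementary components {\it tiles}. Fix a point $p_0$ on no line. For a line $\lambda$, let $V_\lambda$ be the closed half-plane bounded by $\lambda$ that does not contain $p_0$. We write $\lambda\to\infty$ for $d(p_0,\lambda)\to\infty$. The following lemma holds with or without punctures.

\begin{lemma}\label{wall}
Let $\til A\subset\Hyp^2$ be the preimage of a compact set $A\subset S$. Then $\diam\tilde i(V_\lambda\cap\til A)\to0$ as $\lambda\to\infty$.
\end{lemma}

\begin{proof}
Let $W_\lambda=F(\lambda\times\R)$, and let $\lambda^*\subset\Hyp^3$ be the axis of the stabilizer of $\lambda$. Distinct lines have distinct axes, and there are finitely many orbits of lines. So $\diam\lambda^*\to0$. For fixed $T$, the strip $F(\lambda\times[-T,T])$ lies within a hyperbolic distance of $\lambda^*$ that does not depend on $\lambda$, so its diameter tends to zero too. With \eqref{tails} this gives $\diam W_\lambda\to0$. As $W_\lambda$ accumulates on $S^2$, it lies in a closed half-space $U_\lambda$ with $\diam U_\lambda\to0$.

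Since $F$ is proper, there is a closed disk $P\subset\Hyp^2$ with $F^{-1}(o)\subset P\times\R$ and $\til A\subset\Gamma P$. Take $\lambda$ so far away that $P\cap V_\lambda=\emptyset$ and $o\notin U_\lambda$. The degree of $F|_{V_\lambda\times\R}$ is constant on the connected set $\Hyp^3\setminus U_\lambda$. It is zero there, because $o$ is not in the image.

Suppose that $gP$ meets $V_\lambda$, where $g\in\Gamma$. If $gP$ misses $\lambda$, then all of $F^{-1}(go)$ lies in the interior of $V_\lambda\times\R$. The degree of the restriction at $go$ is then one, so $go\in U_\lambda$. If $gP$ meets $\lambda$, then $go$ is within a bounded hyperbolic distance of $W_\lambda$. In both cases $\tilde i(gP)$ lies within a hyperbolic distance of $U_\lambda$ that does not depend on $g$ or $\lambda$. The lemma follows.
\end{proof}

\begin{theorem}\label{closed}
If $S$ is closed, then $\tilde i$ has a continuous extension $\hat i:\Hyp^2\cup S^1\to\Hyp^3\cup S^2$. The limit set of $\Gamma$ equals $\hat i(S^1)$ and is locally connected.
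\end{theorem}

\begin{proof}
Let $\xi\in S^1$. Tiles are compact, so the ray from $p_0$ to $\xi$ crosses infinitely many lines $\lambda_n$. The closure of each $V_{\lambda_n}$ is a neighborhood of $\xi$. By Lemma \ref{wall} with $A=S$, we have $\diam\tilde i(V_{\lambda_n})\to0$. So $\hat i(\xi)=\lim_{p\to\xi}\tilde i(p)$ exists for every $\xi$, and this defines a continuous extension.

Each $\xi$ is a limit of orbit points, so $\hat i(S^1)$ is contained in the limit set. Being closed, invariant and nonempty, it is the whole limit set. A continuous image of a circle in $S^2$ is locally connected.
\end{proof}

\section{Modifications for Punctured Surfaces}\label{punct}

Two things remain: to prove Lemma \ref{chain} in the presence of cusps, and to prove continuity at parabolic points.

\subsection{Chains of Hulls and Horoballs}\label{horo}
Cusps provide shortcuts, so distance from $o$ may grow only logarithmically with height. A hull can now be too large for direct summation, but only if it enters far into a horoball. We shall count each horoball just once.

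\begin{proof}[Proof of Lemma \ref{chain} in general]
The cusps of $N$ lift to disjoint open horoballs $B$ not containing $o$. Put $b_B=e^{-d(o,B)}$. These horoballs are disjoint Euclidean balls in the unit ball, with $\diam B\ge b_B$. Hence $\sum_Bb_B^3<\infty$.

Let $y$ lie over $N^0$. Replace each passage of $[o,y]$ through a horoball, of length $s$ say, by a path of length $2\sinh(s/2)$ on the horosphere. The function $2\sinh(s/2)$ is superadditive and at least $s$. Hence
\begin{equation}\label{exp}
h(y)\le2\sinh\big(d(o,y)/2\big)\le e^{d(o,y)/2}.
\end{equation}

Let $x$ be the point of $K=K_k(p)$ nearest to $o$, and let $t\ge0$ be its depth. We claim that $K$ contains a point $y$ over $N^0$ with $d(x,y)\le t+\log2$. If $t>0$, use the upper half-space model with the horoball containing $x$ based at $\infty$. As $K$ is the convex hull of its ideal points, these cannot all lie strictly outside the hemisphere with summit $x$. So $K$ contains a ray that leaves $x$ horizontally or downwards. After distance $s$ along this ray, the vertical coordinate has been divided by at least $\cosh s\ge e^s/2$. This proves the claim.

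Applying \eqref{high} and \eqref{exp} to $y$ gives
\begin{equation}\label{near}
e^{-d(o,K)}\le2e^{t}m_k^{-2}.
\end{equation}
Since $t\le d(o,K)$ and $m_k\to\infty$, the first assertion of the lemma follows. For the second, fix $p$ and sort the indices $k\ge n$ into two classes.

\smallskip
\noindent{\bf Case 1:} $e^t\le m_k^{3/4}$. By \eqref{small} and \eqref{near}, $\diam K\le8m_k^{-5/4}$.

\smallskip
\noindent{\bf Case 2:} $e^t>m_k^{3/4}$. Assign $k$ to the horoball $B$ containing $x$. The points of $B$ of depth at least $t$ form a horoball containing $x$, at distance $d(o,B)+t$ from $o$. By \eqref{small}, both this horoball and $K$ have diameter at most $4b_Be^{-t}$. So $K$ lies within Euclidean distance $8b_Bm_k^{-3/4}$ of the base point of $B$.

\smallskip
For each $B$ to which some index is assigned, let $k(B)$ be such an index with $m_k$ least. A single Euclidean ball of radius $8b_Bm_{k(B)}^{-3/4}$ contains all the hulls assigned to $B$. The indices $k(B)$ are distinct for distinct $B$.

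The diameter of a connected set is at most the sum of the diameters in any countable cover of it. By H\"older's inequality,
\begin{align*}
\diam\bigcup_{k\ge n}K_k(p)
&\le8\sum_{k\ge n}m_k^{-5/4}+16\sum_Bb_B\,m_{k(B)}^{-3/4}\\
&\le8\sum_{k\ge n}m_k^{-5/4}+16\Big(\sum_Bb_B^3\Big)^{1/3}\Big(\sum_{k\ge n}m_k^{-9/8}\Big)^{2/3}.
\end{align*}
The last expression does not depend on $p$, and it tends to zero by \eqref{sum}.
\end{proof}

\subsection{Continuity at Parabolic Points}

\begin{theorem}\label{punctured}
Let $S$ have punctures, and let $i:S\to N$ be a proper map that induces $\rho$ and sends cusps into cusps. Then the conclusions of Theorem \ref{closed} hold.
\end{theorem}

\begin{proof}
Choose disjoint open horocyclic cusp neighborhoods in $S$ whose closures miss $\gamma$, and let $A$ be their complement. Then $V_\lambda$ is the union of $V_\lambda\cap\til A$ and of closed horodisks that meet this set. The map $\tilde i$ carries the horodisks into an invariant family of horoballs, one at each parabolic point, whose diameters tend to zero. Any fixed horodisk lies in $V_\lambda$ for only finitely many $\lambda$. So Lemma \ref{wall} gives
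\begin{equation}\label{half}
\diam\tilde i(V_\lambda)\to0\qquad\text{as }\lambda\to\infty .
\end{equation}

Let $\xi\in S^1$. If the ray from $p_0$ to $\xi$ crosses infinitely many lines, then $\lim_{p\to\xi}\tilde i(p)$ exists as before. Otherwise the ray eventually stays in a noncompact tile $\tau$. This tile covers a once-punctured polygon, so it lies in a horodisk based at a parabolic point, which must be $\xi$. Thus $\tilde i(\tau)$ lies in a horoball based at the corresponding point $\xi'\in S^2$. Since $\tilde i$ is proper, $\tilde i(q)\to\xi'$ as $q$ tends to infinity within $\tau$.

Now let $p_n\to\xi$ with $p_n\notin\tau$. Each $p_n$ lies beyond a line $\lambda_n$ that contains a side of $\tau$. The half-plane beyond a fixed side does not accumulate at $\xi$, so $\lambda_n\to\infty$. In particular $p_n\in V_{\lambda_n}$ for large $n$. Choose $q_n\in\lambda_n\cap\tau$. Then $\tilde i(q_n)\to\xi'$, and so $\tilde i(p_n)\to\xi'$ by \eqref{half}.

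Thus $\tilde i$ has a limit at every point of $S^1$, and we conclude as in Theorem \ref{closed}.
\end{proof}

\subsection{Local Connectivity}
The last step is the same as in \cite{Mj}.

\begin{theorem}[Anderson-Maskit \cite{AM}]\label{am}
Suppose that an analytically finite Kleinian group has connected limit set, and that each of its simply degenerate surface subgroups without accidental parabolics has locally connected limit set. Then its own limit set is locally connected.
\end{theorem}

\begin{theorem}\label{lc}
If the limit set of a finitely generated Kleinian group is connected, it is locally connected.
\end{theorem}

\begin{proof}
We may assume that the limit set is not $S^2$ and, by Selberg's lemma, that the group is torsion-free. It is analytically finite by the Ahlfors Finiteness Theorem. Theorems \ref{closed} and \ref{punctured} verify the remaining hypothesis of Theorem \ref{am}.
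\end{proof}

\end{document}
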